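\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{mathtools,amssymb,microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\newcommand{\G}{\mathrm{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
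\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Nearly parallel $\G_2$-manifolds with four-torus symmetry]{Compact Nearly Parallel \texorpdfstring{$\G_{2}$}{G2}-Manifolds with Four-Torus Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that compact nearly parallel $\G_2$-manifolds with four-torus
  symmetry exist, and we determine all the torus actions that occur. They
  correspond to the finite sets of primitive vectors in $\bZ^4$ that span $\bR^4$
  and sum to zero. A set of $k$ vectors gives a manifold with $b_2=k-5$ and
  $b_3=3k-10$ whose cone has restricted holonomy $\Spin(7)$. The simplest example
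  is the connected sum of five copies of $S^3\times S^4$. The proof solves a
  sixth-order problem of Minkowski type for convex hypersurfaces in~$\bR^4$.
\end{abstract}

\subjclass{Primary 53C25; Secondary 53A15, 53C29, 57S25}

\maketitle

\section*{Introduction}

A $\G_2$-structure $\varphi$ on a seven-manifold $M$ is nearly parallel if, after
scaling, $d\varphi=4\,{\star\varphi}$. Its metric is then Einstein with positive
scalar curvature, so complete examples are compact with finite fundamental group.
If $M$ is compact and simply connected, the cone over $M$ has holonomy
$\Spin(7)$, $\SU(4)$, $\Sp(2)$ or $\{1\}$, see~\cite{bar}. In the first case the
structure is called proper.

Sasaki-Einstein geometry supplies many examples that are not proper, for instance
by toric methods~\cite{fow}. Proper ones are much rarer. The classical examples
are homogeneous or are squashed $3$-Sasaki manifolds~\cite{fkms}, and Salamon and
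Singhal~\cite{ss} recently found a cohomogeneity-one example on the Berger space
by a computer-assisted argument. Semmelmann, Wang and Wang~\cite{sww} asked
whether a proper example can have non-zero third Betti number.

Russo and Swann~\cite{rs} studied nearly parallel structures with
$T^3$-symmetry. Their main theorem is a local inverse construction, which builds
the geometry near one level set of the multi-moment map. From it they obtain
incomplete structures with $T^4$-symmetry, and they point out that no complete
one is known. We solve the global problem for $T^4$.

Let $T=\bR^4/\bZ^4$ act effectively on a compact connected nearly parallel
$\G_2$-manifold, preserving $\varphi$. We will see that only finitely many orbits
are not free, and that each of these has a circle as stabiliser. The multi-moment
map selects a primitive generator $v\in\bZ^4$ of this circle, which we call the
\emph{weight} of the orbit. Different orbits have different weights.

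\begin{theorem*}
  A finite set $\cV\subset\bZ^4$ of primitive vectors is the set of weights of a
  compact connected nearly parallel $\G_2$-manifold $M$ with effective
  $T^4$-symmetry if and only if
  \begin{equation}\label{eq:balanced}\tag{$*$}
    \cV\text{ spans }\bR^4\qquad\text{and}\qquad\sum_{v\in\cV}v=0 .
  \end{equation}
  The set $\cV$ determines $M$ up to equivariant diffeomorphism. If $\cV$ has $k$
  elements, then
  \begin{equation*}
    \pi_1(M)=\bZ^4/\langle\cV\rangle,\qquad b_2(M)=k-5,\qquad b_3(M)=3k-10,
  \end{equation*}
  and the universal cover of $M$ is proper.
\end{theorem*}

The rank four is optimal, since no five-torus can act effectively, even on an
incomplete example. Every $k\ge5$ occurs with $M$ simply connected, which answers
the question of~\cite{sww}. For $k=5$ we get $\#5(S^3\times S^4)$, a manifold with
no Sasaki-Einstein structure, cf.~\cite{jkpw}. The theorem classifies the
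$T^4$-manifolds that carry an invariant structure. We do not prove that the
structure on each of them is unique.

The cone over $M$ is a toric $\Spin(7)$-manifold in the sense of Madsen and
Swann~\cite{ms}. They found the local equations, the stabilisers and a balancing
condition at trivalent vertices for such manifolds, and our first section is a
version of their analysis for cones. For the corresponding nearly K\"ahler
problem, see~\cite{mn,dixon}. Our starting point is that on a cone the equations
reduce to one scalar equation for a convex hypersurface in $\bR^4$. It prescribes
the first variation of the total affine mean curvature to be a sum of point
masses, one for each weight. Affine differential geometry has been applied to
other torus-invariant metrics of special holonomy in~\cite{lyz,baraglia}. Our
estimates use Calabi's computation for the cubic form~\cite{calabi}, and a
conformal change by a positive supersolution in the spirit of~\cite{shen-ye}.

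The paper is arranged as follows. Section~\ref{sec:symmetry} defines the weights
and shows that \eqref{eq:balanced} is necessary. Section~\ref{sec:reduction}
gives the reduction to affine geometry, and Section~\ref{sec:estimates} proves a
compactness theorem for the resulting hypersurfaces. In
Section~\ref{sec:inverse} we solve the scalar equation by a degree argument and
extend the $\G_2$-structure over the singular orbits. Topology, holonomy and
examples are treated in Section~\ref{sec:examples}.

\section{Torus symmetry and multi-moment map}
\label{sec:symmetry}

Let $(M,\varphi)$ be connected with $d\varphi=4\,{\star\varphi}$. We use the
conventions of~\cite{rs}. Throughout, $(ijk)$ is a cyclic permutation of $(123)$.
In an adapted orthonormal coframe $e^1,\dots,e^7$, with $b^i=e^{4+i}$,
\begin{equation}\label{eq:standard}
  \begin{split}
    \varphi&=e^{123}+e^4\wedge\sum e^i\wedge b^i-\sum e^i\wedge b^{jk},\\
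    \star\varphi&=e^4\wedge b^{123}-e^4\wedge\sum e^{jk}\wedge b^i-\sum e^{jk}\wedge b^{jk}.
  \end{split}
\end{equation}
Let $E_1,\dots,E_7$ be the dual frame. The group $\G_2$ is transitive on
orthonormal pairs. The stabiliser of $(E_1,E_2)$ is $\SU(2)$, which fixes $E_3$
and acts on the span of $E_4,\dots,E_7$ as on $\bC^2$, see~\cite{bryant}. Hence
$\G_2$ is transitive on three-planes on which $\varphi$ vanishes. Taking
complements, a four-plane on which $\star\varphi$ vanishes is spanned by
$E_1,\dots,E_4$ for some adapted frame, and $\star\varphi$ vanishes on no
five-plane.

If a torus preserves $\varphi$, then $\varphi$ restricts to an invariant, hence
closed, form on each orbit. So $\star\varphi$ vanishes on the orbits, and an
effective torus has rank at most four.

Now let $T=\bR^4/\bZ^4$ act effectively, with Lie algebra $\lt=\bR^4$. Define the
invariant map $\nu\colon M\to\lt$ by
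\begin{equation*}
  \varphi(X,Y,Z)=\det(\nu,X,Y,Z),\qquad X,Y,Z\in\lt .
\end{equation*}
Its components are the multi-moment maps of~\cite{rs} for subtori of rank three.

\begin{lemma}\label{lem:stab}
  The map $\nu$ is nowhere zero. An orbit that is not free is an associative
  three-torus. Its stabiliser is the circle tangent to $\nu$, and this acts on
  the normal space as a maximal torus of $\SU(2)$.
\end{lemma}

\begin{proof}
  A stabiliser $\Gamma$ embeds in $\G_2$ and fixes the tangent space to the orbit
  pointwise. Since $\G_2$ has rank two, the orbit has dimension at least two.
  Thus $\Gamma\subset\SU(2)$, and the orbit has dimension at least three. A
  non-trivial element of $\SU(2)$ fixes only $\mathrm{Span}\{E_1,E_2,E_3\}$. So if
  $\Gamma$ is non-trivial, the orbit is associative and $\Gamma$ is a
  one-dimensional Abelian subgroup of $\SU(2)$, hence a maximal torus. Every
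  orbit is tangent to an associative three-plane, so $\nu\ne0$. Finally, any $X$
  tangent to $\Gamma$ has $\det(\nu,X,\cdot,\cdot)=0$.
\end{proof}

In particular these singular orbits are isolated. The \emph{weight} of a singular
orbit is the primitive vector $v\in\bZ^4$ that is a positive multiple of $\nu$
there. We write $S_v\subset T$ for the circle it generates.

Let $M_0$ be the union of the free orbits, and let $\theta$ be the $\lt$-valued
connection form on $M_0$ with kernel orthogonal to the orbits. Locally, choose an
invariant adapted frame with $E_1,\dots,E_4$ tangent to the orbits. There is a
unimodular basis $\xi,y_1,y_2,y_3$ of $\lt^*$, depending on the orbit, such that
the forms $\vartheta^0=\ip\xi\theta$ and $\vartheta^i=\ip{y_i}\theta$ satisfy
\begin{equation}\label{eq:coframe}
  e^i=\vartheta^i,\qquad e^4=\frac{1}{4\sqrt f}\,\vartheta^0,\qquad b^i=-\sqrt f\,\omega^i
\end{equation}
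for a function $f>0$ and a coframe $\omega^i$ on $M_0/T$. Here we apply
$-1\in\SU(2)$, if needed, to get the sign of $e^4$. Then
\begin{equation}\label{eq:phi}
  \begin{split}
    \varphi&=\vartheta^{123}-\tfrac14\vartheta^0\wedge\sum\vartheta^i\wedge\omega^i-f\sum\vartheta^i\wedge\omega^{jk},\\
    4\,{\star\varphi}&=\vartheta^0\wedge\sum\vartheta^{jk}\wedge\omega^i-4f\sum\vartheta^{jk}\wedge\omega^{jk}-f\,\vartheta^0\wedge\omega^{123}.
  \end{split}
\end{equation}
As $\vartheta^{123}=\nu\hook\theta^{0123}$, the dual basis of $\lt$ has the form
$\nu,\nu_1,\nu_2,\nu_3$. The terms of degree three in $\theta$ in
$d\varphi=4\,{\star\varphi}$ give
\begin{equation}\label{eq:dnu}
  d\nu=\sum\nu_i\,\omega^i .
\end{equation}
Therefore $x=\nu/|\nu|$ is a local diffeomorphism $M_0/T\to S^3$.

\begin{proposition}\label{prop:necessary}
  If $M$ is compact, then $x\colon M/T\to S^3$ is a homeomorphism. The weights are
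  distinct and satisfy \eqref{eq:balanced}, and $\pi_1(M)=\bZ^4/\langle\cV\rangle$.
\end{proposition}

\begin{proof}
  By Lemma~\ref{lem:stab}, $Q=M/T$ is a closed connected topological
  three-manifold. Let $Y\subset S^3$ be the finite image of the singular orbits.
  The set $x^{-1}(Y)$ is closed and countable, so its complement is dense and
  connected. On this complement $x$ is a proper local homeomorphism to the simply
  connected space $S^3\setminus Y$, hence a homeomorphism. The fibre over a point
  of $Y$ is the nested intersection of the closures of the preimages of small
  punctured balls. It is therefore connected, and being countable it is a point.
  So $x$ is a homeomorphism and the weights are distinct.

  Orient $Q$ using the orientations of $M$ and $T$. At a point of a singular
  orbit, choose $X_1,X_2,X_3\in\lt$ with values $E_1,E_2,E_3$. Then
  $(v,X_1,X_2,X_3)$ is a positive basis of $\lt$. On the normal space, $v$ acts as
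  $2\pi J$ for a complex structure $J\in\mathfrak{su}(2)$, and all such $J$ are
  conjugate in $\SU(2)$. So the Chern class of $M_0$ on the boundary of a small
  ball about this orbit in $Q$ is $\pm v$, with the same sign for all orbits.
  These spheres together bound, so $\sum v=0$.

  The singular orbits have codimension four, so $\pi_1(M)=\pi_1(M_0)$. This is
  $\bZ^4/\langle\cV\rangle$ by the homotopy sequence of the bundle. It is finite
  by Myers' Theorem, so $\cV$ spans.
\end{proof}

\section{Torus-reduction}
\label{sec:reduction}

\subsection{Convex hypersurfaces}

Identify $\lt$ and $\lt^*$ with Euclidean $\bR^4$, and write $dx$ for the round
measure on $S^3$. We extend functions $p$ on $S^3$ to be homogeneous of degree
one. Write $Dp$ for the Euclidean gradient and $A_p$ for the restriction of the
Euclidean Hessian to $TS^3$. Suppose $A_p>0$, so that $p$ is the support function
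of a locally convex hypersurface. Put
\begin{gather*}
  q=(\det A_p)^{-1/5},\qquad y=Dp,\qquad\xi=Dq,\qquad\nu=x/q,\\
  G=\ip{d\nu}{dy}=A_p/q,\qquad S=A_p^{-1}A_q,\qquad u=\Tr S,\qquad\sigma=\tfrac12(u^2-|S|^2).
\end{gather*}
Then $\ip\nu\xi=1$, $\ip\nu{dy}=0=\ip{d\nu}\xi$ and $d\xi=dy\circ S$. The volume
form of $G$ is $\vol=q^{-4}dx$. Given a positive $G$-orthonormal coframe
$\omega^i$, write $dy=\sum y_i\omega^i$ and $d\nu=\sum\nu_i\omega^i$. Then
$(\xi,y_i)$ and $(\nu,\nu_i)$ are dual unimodular bases.

Thus $G$ is the Blaschke metric of the hypersurface $y$, with outward affine
normal $\xi$, conormal $\nu$ and affine shape operator $S$. Since
$\adj D^2p=q^{-5}xx^T$ on $\bR^4\setminus\{0\}$, everything is equivariant under
$\SL(4,\bR)$. Norms, $\Delta=\Div\grad$ and the Hodge star $*$ refer to $G$, as do
integrals with no measure shown.

We recall the standard structure equations~\cite[Chapter~II]{ns}. The formula
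$X(dy(Y))=dy(\nabla_XY)-G(X,Y)\xi$ defines a torsion-free connection $\nabla$
that preserves $\vol$ and has curvature
\begin{equation}\label{eq:gauss}
  R^\nabla(X,Y)Z=G(Y,Z)SX-G(X,Z)SY .
\end{equation}
The operator $S$ is symmetric, and $(\nabla_XS)Y=(\nabla_YS)X$. If $\bar\nabla$
is the Levi-Civita connection of $G$, then the cubic form $K=\nabla-\bar\nabla$
is totally symmetric and trace-free. In particular $\Delta y=-3\xi$.

For a function $\chi$, we have $D(q\chi)=\chi\xi+dy(\grad\chi)$, as one sees by
pairing with $\nu$ and $d\nu$. Differentiating gives
$N_\chi\coloneqq A_p^{-1}A_{q\chi}=\nabla\grad\chi+\chi S$. Taking traces and
using the symmetry of $\nabla S$, we get
\begin{equation}\label{eq:traces}
  \Delta\chi+u\chi=\Tr N_\chi,\qquad
  \Div\bigl((u-S)\grad\chi\bigr)+2\sigma\chi=\Tr\bigl((u-S)N_\chi\bigr).
\end{equation}
Note that $N_\chi=0$ for the components of $\nu$, and that $N_\rho=\Id$ for
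$\rho=p/q$. With $S_0$ the trace-free part of $S$, define
\begin{equation}\label{eq:P}
  P=-\Delta u-u^2+5\sigma=-\Delta u+\tfrac32u^2-\tfrac52|S|^2=-\Delta u+\tfrac23u^2-\tfrac52|S_0|^2 .
\end{equation}

\subsection{The nearly parallel condition}

\begin{proposition}\label{prop:local}
  Let $p$ be smooth with $A_p>0$ on an open subset of $S^3$. Let $\theta$ be a
  connection on a principal $T$-bundle over this set, and let $f>0$. The
  $\G_2$-structure \eqref{eq:phi} is nearly parallel if and only if $f=u/40$ and
  \begin{equation}\label{eq:F}
    d\theta=F\coloneqq\tfrac1{20}{*}\bigl(2\nu\,du+3u\,d\nu-5\,d\nu\circ S\bigr).
  \end{equation}
  The form $F$ satisfies $dF=-\frac1{10}P\nu\,\vol$. Every $T$-invariant nearly
  parallel $\G_2$-structure arises in this way near a free orbit.
\end{proposition}

\begin{proof}
  Write $d\theta=F^0\nu+\sum F^i\nu_i$ and $df=\sum f_i\omega^i$. We have
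  $\vartheta^{123}=\nu\hook\theta^{0123}$,
  $\sum\vartheta^i\wedge\omega^i=\langle\theta\wedge dy\rangle$ and
  $\sum\vartheta^i\wedge\omega^{jk}=\langle\theta\wedge{*dy}\rangle$. Using
  $d\xi=dy\circ S$ and $\Delta y=-3\xi$, we find
  \begin{align*}
    d\vartheta^{123}&=\vartheta^0\wedge\sum\vartheta^{jk}\wedge\omega^i+\sum\vartheta^{jk}\wedge F^i,\\
    d\Bigl(\vartheta^0\wedge\sum\vartheta^i\wedge\omega^i\Bigr)
    &=\sum_{i,l}(u\delta_{il}-S_{il})\,\vartheta^{jk}\wedge{*\omega^l}\\
    &\qquad+\sum\vartheta^i\wedge F^0\wedge\omega^i-\vartheta^0\wedge\sum F^i\wedge\omega^i,\\
    d\Bigl(f\sum\vartheta^i\wedge\omega^{jk}\Bigr)&=\Bigl(3f\vartheta^0-\sum f_i\vartheta^i\Bigr)\wedge\vol .
  \end{align*}
  Compare the coefficients of $\vartheta^{jk}$, $\vartheta^i$ and $\vartheta^0$.
  The equation $d\varphi=4\,{\star\varphi}$ becomes
  \begin{equation*}
    F^i=\tfrac14\sum_l\bigl((u-16f)\delta_{il}-S_{il}\bigr){*\omega^l},\qquad
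    F^0=4\,{*df},\qquad\sum F^i\wedge\omega^i=8f\,\vol .
  \end{equation*}
  Given the first equation, the third says $u/2-12f=8f$. So $f=u/40$, and the
  first two are \eqref{eq:F}. Next,
  $20F=*\bigl(2(\nu\,du-u\,d\nu)+5\,d\nu\circ(u-S)\bigr)$, and \eqref{eq:traces}
  gives $20\,dF=(2\Delta u+2u^2-10\sigma)\nu\,\vol$.

  For the last claim, start from \eqref{eq:phi} and \eqref{eq:dnu}, and put
  $\beta=\sum y_i\omega^i$. The pairings of $\nu$ with $\beta$, $d\beta$ and $d\xi$
  all vanish. Hence contracting the terms of degree two in $\theta$ in
  $d\varphi=4\,{\star\varphi}$ with $\nu$ leaves only $d\beta=0$. Write
  $\beta=dy$ and $p=\ip xy$. Then $y=Dp$ and $|\nu|A_p=\sum(\omega^i)^2$.
  Unimodularity gives $\det A_p=|\nu|^5$, so $\nu=x/q$ and $\xi=Dq$.
\end{proof}

\subsection{Integral identities}

Now let $p$ be defined on all of $S^3$, and put $\Omega=\int1$ and $\cE=\int u$.
By \eqref{eq:traces},
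\begin{equation}\label{eq:weak}
  \int u\chi=\int\Tr N_\chi,\qquad\int P\chi=\tfrac12\int\Tr\bigl((3u-5S)N_\chi\bigr).
\end{equation}
In particular
\begin{equation}\label{eq:mink}
  \int u\nu=0=\int P\nu,\qquad\int u\rho=3\Omega,\qquad\int P\rho=2\cE .
\end{equation}
Under a variation $\dot p=q\chi$, with $b=\Tr N_\chi$, we have
\begin{equation}\label{eq:variation}
  \dot q=-\tfrac15bq,\qquad\dot{\vol}=\tfrac45b\,\vol,\qquad\dot u=-\Tr(N_\chi S)-\tfrac15(\Delta b+ub).
\end{equation}
So \eqref{eq:weak} gives $\dot\Omega=\frac45\int u\chi$ and
$\dot\cE=\frac25\int P\chi$. Replacing $p$ by $tp$ multiplies $\Omega$ by
$t^{12/5}$ and $\cE$ by $t^{4/5}$. By $\SL(4,\bR)$-invariance, replacing $p$ by
$p\circ L$ with $\det L>0$ multiplies them by $(\det L)^{3/5}$ and
$(\det L)^{1/5}$. Differentiating at the identity, for every matrix $L$ we obtain
\begin{equation}\label{eq:moments}
  \int\ip{L\nu}y\,u=\tfrac34\Omega\Tr L,\qquad\int\ip{L\nu}y\,P=\tfrac12\cE\Tr L .
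\end{equation}

\section{A priori estimates}
\label{sec:estimates}

Call $p\in C^\infty(S^3)$ \emph{admissible} if $A_p>0$, $u>0$ and $P\ge0$. This
property is preserved by scaling, by adding linear functions and by
$\SL(4,\bR)$. We show that, up to these operations, the admissible functions form
a bounded set. In this section, up to Proposition~\ref{prop:compact}, the letter
$C$ denotes universal constants.

\begin{lemma}\label{lem:integral}
  If $p$ is admissible and $\Omega=1$, then $\int(u^2+|S|^2+|K|^4)\le C$.
\end{lemma}

\begin{proof}
  \emph{Step 1: $\cE\le C$.} Let $V(t)$ be the volume of the convex body with
  support function $p+tq$, for small $t$. Then $V'(0)=\Omega$ and $V''(0)=\cE$. By
  the Brunn-Minkowski inequality $V^{1/4}$ is concave, so
  $\cE\le3\Omega^2/(4V(0))$. The affine isoperimetric inequality
  $\Omega^5\le CV(0)^3$, see~\cite[\S10.5]{schneider}, gives the claim.

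  \emph{Step 2: a Sobolev inequality.} Let $\bar R$ be the curvature of $G$. The
  skew and symmetric parts of \eqref{eq:gauss} give
  \begin{equation}\label{eq:gc}
    \begin{gathered}
      \bar R(X,Y)=-[K_X,K_Y]+O(|S|),\qquad(\bar\nabla_XK)_Y-(\bar\nabla_YK)_X=O(|S|),\\
      \Ric_G(X,X)=\Tr K_X^2+\tfrac12\bigl(u|X|^2+G(SX,X)\bigr).
    \end{gathered}
  \end{equation}
  Put $W=\frac12\log u$ and $\hat G=uG$. The conformal change formulae in
  dimension three give
  \begin{equation*}
    \begin{split}
      \Ric_{\hat G}+\Hess_{\hat G}W-dW\otimes dW
      &=\Ric_G-\frac{\Delta u}{2u}G+2\bigl(|dW|^2G-dW\otimes dW\bigr)\\
      &\ge\Ric_G-\frac{\Delta u}{2u}G .
    \end{split}
  \end{equation*}
  Let $X$ be a $G$-unit vector and write $G(SX,X)=tu$. Then
  $|S|^2\ge(t^2+\frac12(1-t)^2)u^2$. By \eqref{eq:gc} and $P\ge0$, the last
  expression evaluated on $X$ is at least
  \begin{equation*}
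    u\Bigl(\tfrac12(1+t)-\tfrac34+\tfrac54\bigl(t^2+\tfrac12(1-t)^2\bigr)\Bigr)
    =u\Bigl(\tfrac3{10}+\tfrac{15}8\bigl(t-\tfrac15\bigr)^2\Bigr).
  \end{equation*}
  So $\hat G$, with the probability measure
  $\mu=e^{-W}\vol_{\hat G}/\cE=u\,\vol/\cE$, satisfies the Bakry-\'Emery condition
  $CD(3/10,4)$. The condition $CD(c,n)$, with $c>0$ and $n>2$, implies
  $\norm w_{2n/(n-2)}^2\le\norm w_2^2+\frac{4(n-1)}{n(n-2)c}\norm{dw}_2^2$
  \cite[Theorem~6.8.3]{bgl}. Here this reads
  \begin{equation}\label{eq:sobolev}
    \Bigl(\int w^4\,d\mu\Bigr)^{1/2}\le\int w^2\,d\mu+\frac5\cE\int|dw|^2 .
  \end{equation}

  \emph{Step 3: Moser iteration.} Put $Z(a)=\int u^a\,d\mu$, and let $|a|\le1/2$.
  Multiplying $\Delta u\le\frac23u^2$ by $u^{a-1}$ gives
  $(1-a)\int u^{a-2}|du|^2\le\frac23\cE Z(a)$. So \eqref{eq:sobolev} with
  $w=u^{a/2}$ yields
  \begin{equation*}
    Z(2a)^{1/2}\le\bigl(1+\tfrac53a^2\bigr)Z(a)\le e^{2a^2}Z(a).
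  \end{equation*}
  Iterating over $a=\pm2^{-n}$, $n\ge1$, we get
  $Z(\pm1)\le\exp(2\pm\int\log u\,d\mu)$. Hence $Z(1)Z(-1)\le e^4$, which says
  $\Omega\int u^2\le e^4\cE^2$. As $\int P\ge0$, we also have
  $\int|S|^2\le\frac35\int u^2$.

  \emph{Step 4: the cubic form.} We follow Calabi~\cite{calabi}, using an
  orthonormal frame and summing over all indices. Integration by parts and the
  Ricci identity give
  \begin{multline*}
    \int\Bigl|\sum\bar\nabla_aK_a\Bigr|^2-\int\sum\ip{\bar\nabla_aK_b}{\bar\nabla_bK_a}\\
    =\int\sum\Bigl(\Tr\bigl(\bar R_{ab}[K_a,K_b]\bigr)+\Ric_{ab}\Tr(K_aK_b)\Bigr).
  \end{multline*}
  By \eqref{eq:gc}, and because $K$ is symmetric and trace-free,
  $\sum\bar\nabla_aK_a=O(|S|)$ and
  $\sum\ip{\bar\nabla_aK_b}{\bar\nabla_bK_a}\ge|\bar\nabla K|^2-C|S|^2$. So the left
  side is at most $C\int|S|^2$. The integrand on the right is
  \begin{equation*}
    \sum|[K_a,K_b]|^2+\sum(\Tr K_aK_b)^2+O(|S||K|^2)\ge\tfrac13|K|^4-C|S||K|^2 .
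  \end{equation*}
  Thus $\int|K|^4\le C\int|S|^2$.
\end{proof}

A \emph{chart} at $x_0\in S^3$ is a unimodular basis $v_0,\dots,v_3$ of $\bR^4$
with $v_0=\nu(x_0)$, such that $p(z)\coloneqq p(v_0+\sum z_iv_i)$ has
$D^2p(0)=\Id$. Define $q(z)$ in the same way, so $q(0)=1$. Charts exist at every
point, and in a chart
\begin{equation}\label{eq:chart}
  \begin{gathered}
    \det D^2p=q^{-5},\qquad\nu=\frac{(1,z)}q,\qquad G=\frac{D^2p}q,\qquad S=(D^2p)^{-1}D^2q,\\
    2G(K_{\partial_a}\partial_b,\partial_c)=q^{-1}p_{abc}+q^{-2}(p_{ab}q_c+p_{bc}q_a+p_{ca}q_b).
  \end{gathered}
\end{equation}
These formulae are preserved by the rescaling
\begin{equation}\label{eq:rescale}
  p(z)\mapsto r^{-2}p(rz),\qquad q(z)\mapsto q(rz),
\end{equation}
which multiplies $\int(|S|^2+|K|^4)$ by $r$. Write $B_r=\{|z|<r\}$.

\begin{proposition}\label{prop:compact}
  After scaling, adding a linear function and applying an element of
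  $\SL(4,\bR)$, an admissible $p$ has $\Omega=1$ and satisfies
  \begin{equation}\label{eq:bounds}
    C^{-1}\le A_p\le C,\qquad\norm p_{C^{2,1/4}}\le C,\qquad\norm u_{L^2}\le C,\qquad\cE\ge C^{-1}.
  \end{equation}
\end{proposition}

\begin{proof}
  Scale so that $\Omega=1$. We claim that for small universal constants
  $\varepsilon$ and $r_0$, each point has a chart with $|D^2p-\Id|\le\varepsilon$
  on $B_{r_0}$. By continuity there is such a chart on some $B_r$. So it suffices
  to show that $r$ can be doubled whenever $r\le r_0$.

  Rescale by \eqref{eq:rescale} so that $r=1$. By Lemma~\ref{lem:integral}, we now
  have $\int(|S|^2+|K|^4)\le\delta^4$, where $\delta^4=Cr_0\le1$. Suppose
  $\frac14\le D^2p\le4$ on $B_R$, with $1\le R\le4$. Then
  $\norm{D^2q}_{L^2(B_R)}\le C\delta$. By the Sobolev and Morrey inequalities,
  there is a function $\ell=1+\ip az$ with
  \begin{equation}\label{eq:q-affine}
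    \norm{q-\ell}_{W^{1,6}(B_R)}+\sup_{B_R}|q-\ell|\le C\delta .
  \end{equation}
  The formula for $K$ in \eqref{eq:chart} and Morrey's inequality give
  \begin{equation}\label{eq:morrey}
    \sup_{B_R}|D^2p-\Id|\le C\norm{D^3p}_{L^4(B_R)}\le C\bigl(\delta+\norm{Dq}_{L^4(B_R)}\bigr).
  \end{equation}
  On $B_1$ we have $|q-1|\le C\varepsilon$, so $|a|\le C(\varepsilon+\delta)$. For
  small $\varepsilon$ and $\delta$, the right side of \eqref{eq:morrey} is thus at
  most $1/2$. By continuity in $R$, these estimates hold with $R=4$.

  Pass to the chart with basis $v_0$, $v_i-a_iv_0$. In it $\tilde z=z/\ell$,
  $\tilde p=p/\ell$ and $\tilde q=q/\ell$. Since $a$ is small, the change of
  coordinates is $C^1$-close to the identity, and the image of $B_4$ contains
  $B_2$. The invariance of $G$ gives $\frac14\le D^2\tilde p\le4$ there. By
  \eqref{eq:q-affine}, $\norm{D\tilde q}_{L^4(B_2)}\le C\delta$. So
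  \eqref{eq:morrey} gives $|D^2\tilde p-\Id|\le C\delta$ on $B_2$. Choosing $\delta$
  after $\varepsilon$ proves the claim. The same estimates bound $D^3p$ in
  $L^4(B_{r_0})$, and hence $D^2p$ in $C^{1/4}(B_{r_0})$.

  In these charts, $G$-lengths and Euclidean lengths agree within a factor of two.
  So $G$-balls of radius $r_0/20$ have volume at least $C^{-1}$. As $\Omega=1$, at
  most $C$ balls of radius $r_0/10$ cover $S^3$. If two of them meet, then
  $B_{r_0/10}$ in the first chart lies in $B_{r_0}$ in the second. The formula
  $\nu=(1,z)/q$, applied at the centre and at one point on each axis, shows that
  the matrix relating the two bases is bounded. Make one of the bases standard
  using $\SL(4,\bR)$. Since $S^3$ is connected, all the others are then bounded,
  and they are unimodular. This gives the first three bounds, after subtracting a
  linear function. The last follows from $3=\int u\rho\le\cE\sup\rho$.
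\end{proof}

Higher estimates come from viewing the definitions as a system,
\begin{equation}\label{eq:system}
  \det A_p=q^{-5},\qquad\Tr(A_p^{-1}A_q)=u,\qquad-\Delta u=P+u^2-5\sigma .
\end{equation}

\begin{lemma}\label{lem:bootstrap}
  Consider a family of smooth functions $p$, on a domain in $S^3$ or in a chart,
  that satisfy the first three bounds of \eqref{eq:bounds} and have $P$ bounded in
  $L^1$. On compact subsets the following hold.
  \begin{enumerate}
  \item $u$ is bounded in $W^{1,s}$ for $s<3/2$, $q$ is bounded in $W^{2,s}$ for
    $s<3$, and $p$ is bounded in $W^{3,s}$ for $s<\infty$.
  \item If $P=cu+q^5m$, with $c$ a bounded constant and $m$ bounded in every
    $C^n$, then $p$ is bounded in every $C^n$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The second equation of \eqref{eq:system}, and the derivative of the first, are
  uniformly elliptic linear equations for $q$ and $Dp$ with H\"older coefficients.
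  So $W^{2,s}$-estimates and Schauder estimates apply~\cite{gt}. In particular an
  $L^s$-bound on $u$ gives one on $S$. The third equation has divergence form, and
  its right side is bounded in $L^1$. By~\cite{stampacchia}, $u$ is bounded in
  $W^{1,s}$ for $s<3/2$, and so in $L^s$ for $s<3$. This bounds $q$ in $W^{2,s}$
  for $s<3$. Hence $Dq$ is bounded in every $L^s$, and (1) follows.

  In case (2), $\Delta u$ is now bounded in $L^s$ for $s<3/2$. So $u$, $S$ and
  $\Delta u$ are bounded in every $L^s$, and $u$ is bounded in a H\"older space.
  Now apply Schauder estimates repeatedly to $q$, $p$ and $u$ in turn.
\end{proof}

Note that for admissible $p$ we have $\int|P|=\int P\le\frac23\int u^2$.

\section{Inverse construction}
\label{sec:inverse}

\subsection{A problem of Minkowski type}

We wish to prescribe $q^{-5}P$. To do so we use the family of equations
\begin{equation}\label{eq:path}
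  q^{-5}\bigl(P-2(1-\tau)u\bigr)=\tau m,\qquad0<\tau\le1,
\end{equation}
where $m$ is smooth and positive with $\int x\,m\,dx=0$. The unit sphere $p=1$ has
$u=3$ and $P=6$, so it solves \eqref{eq:path} for $m=6$ and all $\tau$. From now
on we take $p$ to be $L^2(dx)$-orthogonal to the linear functions.

\begin{lemma}\label{lem:position}
  Suppose $\int m\,dx\le\Lambda$ and $\int|\ip\ell x|\,m\,dx\ge1/\Lambda$ for all
  unit vectors~$\ell$. Then every admissible solution of \eqref{eq:path} satisfies
  \eqref{eq:bounds}, with $C$ depending only on~$\Lambda$.
\end{lemma}

\begin{proof}
  By \eqref{eq:moments}, for every matrix $L$,
  \begin{equation}\label{eq:gamma}
    \int\ip{Lx}y\,m\,dx=\gamma\Tr L,\qquad\text{where}\quad\tfrac12\cE=\tau\gamma+\tfrac32(1-\tau)\Omega .
  \end{equation}
  Let $\Sigma$ be the convex body with support function $p$. Take
  $L=\ell\ell^T$. Since $\int x\,m\,dx=0$, we may subtract a constant from
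  $\ip\ell y$. So $\gamma$ is at most $\Lambda$ times the width of $\Sigma$ in the
  direction $\ell$. Next take $L=\Id$. If $w$ is the difference of two points of
  $\Sigma$, then $p$ is at least $\frac12|\ip wx|$ plus a linear function. Hence
  $4\gamma=\int pm\,dx\ge\diam\Sigma/(2\Lambda)$. Thus all widths of $\Sigma$ are
  comparable to $\gamma$.

  By Proposition~\ref{prop:compact}, $p=t\,p_0\circ L_0$ up to a linear function,
  where $t>0$, $L_0\in\SL(4,\bR)$ and $p_0$ satisfies \eqref{eq:bounds} with
  $\Omega(p_0)=1$. The widths of the body of $p_0$ are comparable to one. So $L_0$
  is bounded and $\gamma$ is comparable to $t$. Moreover $\cE$ is comparable to
  $t^{4/5}$, and $\Omega=t^{12/5}$. By \eqref{eq:gamma},
  $\tau t^{1/5}+(1-\tau)t^{8/5}$ is comparable to one, and hence so is~$t$.
\end{proof}

Together with Lemma~\ref{lem:bootstrap}, this makes the admissible solutions
precompact in $C^\infty$, uniformly in $\tau$, when $m$ varies in a
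$C^\infty$-compact set. A limit has $u\ge0$, $\Delta u\le\frac23u^2$ and $\cE>0$.
By the strong maximum principle $u>0$, so the limit is admissible.

\begin{lemma}\label{lem:start}
  For $m=6$ and small $\tau>0$, the only admissible solution of \eqref{eq:path} is
  $p=1$. The linearisation there is injective modulo linear functions.
\end{lemma}

\begin{proof}
  Let $\chi$ be a spherical harmonic with $\Delta\chi=-\lambda\chi$, so
  $\lambda\in\{0,3,8,15,\dots\}$. At $p=1$, \eqref{eq:variation} gives
  $b=(3-\lambda)\chi$ and $\dot u=(\lambda-8)b/5$, and $\dot P=(\lambda+4)\dot u$.
  So the linearisation of the left side of \eqref{eq:path} multiplies $\chi$ by
  \begin{equation}\label{eq:spectrum}
    -\tfrac15(\lambda-3)\bigl((\lambda-8)(\lambda+2)+2\tau(\lambda+7)\bigr).
  \end{equation}
  For $0<\tau\le1$ this vanishes only when $\lambda=3$.

  Let $p_n$ be admissible solutions with $\tau_n\to0$. A subsequence converges
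  smoothly to an admissible $p$ with $P=2u$. Then \eqref{eq:mink} gives
  $\cE=3\Omega$. Dividing \eqref{eq:P} by $u$ and integrating, we get
  \begin{equation*}
    2\Omega=\tfrac23\cE-\int\Bigl(|d\log u|^2+\frac{5|S_0|^2}{2u}\Bigr).
  \end{equation*}
  Hence $S=\Id$. A compact affine hypersphere is an ellipsoid, by the theorem of
  Blaschke and Deicke~\cite[Chapter~III]{ns}. So $p^2=\sum a_l^2x_l^2$ in suitable
  orthonormal coordinates.

  For symmetric trace-free $L$, integration by parts turns \eqref{eq:gamma} into
  $5\int\ip{Lx}x\,p_n\,dx=0$. So $p_n$ and $p$ are orthogonal to the harmonics with
  $\lambda=8$. Exchanging $x_1$ and $x_2$ shows that $\int(x_1^2-x_2^2)p\,dx$ has
  the sign of $a_1^2-a_2^2$, and similarly for the other pairs. Thus $p$ is
  constant, and $u=3$ gives $p=1$.

  Now $\chi_n=p_n-1$ is orthogonal to the harmonics with $\lambda=3,8$. On such
  functions, \eqref{eq:spectrum} with $\tau=0$ is bounded below as an operator of
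  Sobolev spaces $H^8\to H^2$. Subtracting the equations for $p_n$ and $1$ gives
  $\norm{\chi_n}_{H^8}\le C(\tau_n+\norm{\chi_n}_{H^8})\norm{\chi_n}_{H^8}$. So
  $\chi_n=0$ for large $n$ in the subsequence, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:minkowski}
  For each smooth $m>0$ on $S^3$ with $\int x\,m\,dx=0$, there is an admissible
  $p$ with $q^{-5}P=m$.
\end{theorem}

\begin{proof}
  Let $X^n\subset H^n(S^3)$ be the orthogonal complement of the linear functions.
  Let $\mathcal U\subset X^8$ be the open set where $A_p>0$ and $u>0$. By
  \eqref{eq:mink}, the difference of the two sides of \eqref{eq:path} defines a
  smooth map $\Psi_{\tau,m}\colon\mathcal U\to X^2$. By \eqref{eq:variation}, its
  linearisation is a scalar elliptic operator whose principal part is a positive
  multiple of $\Delta^3$. We have removed four dimensions from both source and
  target, so $\Psi_{\tau,m}$ is Fredholm of index zero. Its zeros are smooth, by
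  Schauder theory for \eqref{eq:system}, and hence admissible.

  Take $\tau_0$ as in Lemma~\ref{lem:start}, and move $(\tau,m)$ linearly from
  $(\tau_0,6)$ to $(1,6)$ and then to $(1,m)$. We have seen that the zeros along
  this path form a compact subset of $\mathcal U$. Fredholm maps are locally
  proper, so Smale's degree modulo two~\cite{smale} is defined on a neighbourhood
  of this set and is constant along the path. At the start there is exactly one
  zero, and it is non-degenerate. So $\Psi_{1,m}$ has a zero.
\end{proof}

\subsection{Point masses}

Let $\cV$ be a finite set of primitive vectors satisfying \eqref{eq:balanced}.
Put $x_v=v/|v|$ and $Q_0=S^3\setminus\{x_v:v\in\cV\}$.

\begin{proposition}\label{prop:atoms}
  There is a function $p$ on $S^3$ with $A_p>0$ and the regularity listed in
  Lemma~\ref{lem:bootstrap}\textup{(1)}, such that $p$ is smooth with $u>0$ on
  $Q_0$ and, as distributions,
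  \begin{equation}\label{eq:atoms}
    P\,\vol=10\sum_{v\in\cV}q(v)\,\delta_{x_v}.
  \end{equation}
\end{proposition}

\begin{proof}
  Apply the heat flow of the round sphere to $10\sum|v|\delta_{x_v}$ for time
  $1/n$. This gives smooth positive functions $m_n$, with $\int x\,m_n\,dx=0$
  because $\sum v=0$. They tend to zero smoothly on compact subsets of $Q_0$. As
  $\cV$ spans, they satisfy the hypotheses of Lemma~\ref{lem:position} with a
  common $\Lambda$.

  Let $p_n$ be the solutions from Theorem~\ref{thm:minkowski}. By
  Lemma~\ref{lem:bootstrap}, a subsequence converges in $C^2(S^3)$, and smoothly
  on compact subsets of $Q_0$. Moreover $u_n$ converges weakly in $W^{1,s}$ for
  $1<s<3/2$. The $S_n$ are bounded in $L^{5/2}$ and converge almost everywhere, so
  they converge in $L^2$. We may therefore pass to the limit in
  $P_n\vol_n=q_nm_n\,dx$, which gives \eqref{eq:atoms}. The limit has $u\ge0$ and
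  $\cE>0$, so $u>0$ on $Q_0$ by the strong maximum principle.
\end{proof}

Fix a chart at $x_v$, and put $R=|z|$ and $\kappa=q(v)$, so $v=\kappa v_0$. We
write $O_*(R^a)$ for a quantity whose derivatives of order $n$ are $O(R^{a-n})$
for all $n\ge0$. Let $*_0$ and $\Delta_0$ be the Euclidean operators of the chart.

\begin{lemma}\label{lem:expansion}
  For every $\varepsilon>0$, both $D^2p-\Id$ and $q-1$ are
  $O_*(R^{1-\varepsilon})$, and
  \begin{equation*}
    u=\frac{10\kappa}{4\pi R}+O_*(R^{-\varepsilon}),\qquad
    F=F_0+O_*(R^{-1-\varepsilon}),\qquad F_0\coloneqq v\,{*_0d}\Bigl(\frac1{4\pi R}\Bigr).
  \end{equation*}
\end{lemma}

\begin{proof}
  Sobolev embedding shows that $D^2p-\Id$ and $q-1$ are $O(R^{1-\varepsilon})$.
  Subtract the affine part of $p$ at $0$ and rescale by \eqref{eq:rescale}. On a
  fixed annulus the rescaled functions have $P=0$ and satisfy the hypotheses of
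  Lemma~\ref{lem:bootstrap}(2), uniformly as $r\to0$. So they are bounded in every
  $C^n$. Interpolating with the $C^0$-estimate gives the first claim, since
  $\varepsilon$ is arbitrary. Hence $S$ and $u$ are $O_*(R^{-1-\varepsilon})$.

  Equation \eqref{eq:atoms} now says
  $-\Delta_0u=10\kappa\,\delta_0+\Div_0Y+h$ as distributions, with
  $Y=O_*(R^{-1-\varepsilon})$ and $h=O_*(R^{-2-\varepsilon})$. After cutting off,
  the Newtonian potentials of $\Div_0Y$ and $h$ are $O(R^{-\varepsilon})$. This
  gives the expansion of $u$, and its derivatives are controlled by interior
  estimates on annuli. Finally substitute in \eqref{eq:F}, using
  $\nu=v_0+O_*(R^{1-\varepsilon})$.
\end{proof}

\subsection{The singular orbits}

We need a regularity statement, which we prove with harmonic coordinates in the
manner of~\cite{dk}.

\begin{lemma}\label{lem:regularity}
  Let $\varphi$ be a $\G_2$-structure of class $W^{1,8}_{\mathrm{loc}}$ on a
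  seven-manifold. Suppose it is smooth and nearly parallel outside a closed set of
  measure zero. Then $\varphi$ is smooth in harmonic coordinates.
\end{lemma}

\begin{proof}
  Harmonic coordinates exist and are of class $W^{2,8}$, see
  \cite[Chapter~3, \S9]{taylor}. In them $\varphi$ is still $W^{1,8}$, and so
  H\"older continuous. Almost everywhere we have $d\varphi=4\,{\star\varphi}$,
  $d{\star\varphi}=0$ and $\sum g^{ab}\Gamma^c_{ab}=0$. This is a system
  $\sum\mathcal A^a(\varphi)\partial_a\varphi=\mathcal B(\varphi)$ with smooth
  $\mathcal A^a$ and $\mathcal B$.

  We check that its symbol at a unit covector $\zeta$ is injective. By the first
  equation, an element $\dot\varphi$ of the kernel lies in
  $\zeta\wedge\Lambda^2\zeta^\perp$. Decomposing under $\SU(3)$, we may write
  $\dot\varphi=\zeta\wedge(X\hook\varphi)+\zeta\wedge\beta$ with
  $\beta\in\mathfrak{su}(3)$. The first term is the action of $\zeta\otimes X$ on
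  $\varphi$, so it changes $\star\varphi$ by $\zeta\wedge(X\hook{\star\varphi})$.
  The second lies in $\Lambda^3_{27}$, so it changes $\star\varphi$ by
  $-{\star(\zeta\wedge\beta)}$. The second equation thus gives $\beta=0$. Then
  $\dot g=\zeta\otimes X^\flat+X^\flat\otimes\zeta$, and the third equation gives
  $0=\dot g(\zeta,\cdot)-\frac12(\Tr\dot g)\zeta=X^\flat$.

  Applying $\sum\partial_b\circ(\mathcal A^b)^T$ therefore gives a system in
  divergence form that has H\"older coefficients and satisfies the
  Legendre-Hadamard condition. Schauder theory~\cite[Chapter~III]{giaquinta} gives
  $\varphi\in C^{1,\alpha}$, and then smoothness by iteration.
\end{proof}

\begin{theorem}\label{thm:existence}
  Every finite set $\cV$ of primitive vectors satisfying \eqref{eq:balanced} is
  the set of weights of a compact connected nearly parallel $\G_2$-manifold with
  effective $T$-action.
\end{theorem}

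\begin{proof}
  Take $p$ from Proposition~\ref{prop:atoms}. On $Q_0$ the form $F$ is closed, by
  Proposition~\ref{prop:local}. By Lemma~\ref{lem:expansion}, its period on a small
  sphere about $x_v$ is $-v\in\bZ^4$, and these spheres generate $H_2(Q_0,\bZ)$. So
  there is a principal $T$-bundle $M_0\to Q_0$ with a connection $\theta$ of
  curvature $F$. Proposition~\ref{prop:local} gives an invariant nearly parallel
  structure $\varphi$ on $M_0$.

  Fix $v$ and a chart at $x_v$. Our model is $M_v=T\times_{S_v}\bC^2$, where $S_v$
  acts on $\bC^2$ by the Hopf action. It is covered by
  $\mathrm{Span}\{v_1,v_2,v_3\}\times\bC^2$, with coordinates $t^i$ on the first
  factor. View $\bC^2\setminus\{0\}\to\bR^3\setminus\{0\}$ as an $\bR/\bZ$-bundle
  with the standard connection $\eta$, where $d\eta=*_0d(1/4\pi R)$. Then
  $\theta_0=\eta\,v+\sum dt^i\,v_i$ is a connection on the free part of $M_v$, with
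  curvature $F_0$. Put $f_0=\kappa/(16\pi R)$, and define $\varphi_0$ by the
  coframe
  \begin{equation}\label{eq:model}
    e^i=dt^i,\qquad e^4=\frac{\kappa\,\eta}{4\sqrt{f_0}},\qquad b^i=-\sqrt{f_0}\,dz_i .
  \end{equation}
  The forms $e^4,b^1,b^2,b^3$ give the Gibbons-Hawking description~\cite{gh} of
  flat $\bC^2$, with radius $r=(\kappa R/4\pi)^{1/2}$. We have
  $\varphi_0=dt^{123}-\sum dt^i\wedge(e^4\wedge b^i+b^{jk})$, and the bracketed
  forms are parallel K\"ahler forms on $\bC^2$. So $\varphi_0$ is a smooth flat
  $\G_2$-structure on all of $M_v$.

  Fix $\varepsilon<1/4$. The form $F-F_0$ is closed and is
  $O_*(R^{-1-\varepsilon})$. Radial integration from the origin converges and gives
  a primitive $\beta=O_*(R^{-\varepsilon})$. The punctured ball is simply
  connected, so over it we may identify $(M_0,\theta)$ with the free part of $M_v$
  equipped with $\theta_0+\beta$. These identifications add one orbit for each $v$
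  and produce a compact connected $T$-manifold $M$.

  We compare the coframes \eqref{eq:coframe} and \eqref{eq:model}, taking
  $\omega=G^{1/2}dz$. In the basis dual to the chart, $\xi=(q-\ip z{Dq},Dq)$ and
  $y=(p-\ip z{Dp},Dp)$. By Lemma~\ref{lem:expansion},
  \begin{gather*}
    \xi=\bigl(1+O_*(R^{1-\varepsilon}),\,O_*(R^{-\varepsilon})\bigr),\qquad
    y_i=\bigl(O_*(R),\,(\delta_{il})_l+O_*(R^{1-\varepsilon})\bigr),\\
    f/f_0=1+O_*(R^{1-\varepsilon}),\qquad G=\Id+O_*(R^{1-\varepsilon}).
  \end{gather*}
  In the flat metric of $M_v$, the quantities $|dz_i|$, $1/|\eta|$ and
  $f_0^{-1/2}$ are comparable to $r$, and $R$ is comparable to $r^2$. So the two
  coframes differ by $O(r^{1-2\varepsilon})$. The covariant derivative of
  \eqref{eq:model} is $O(1/r)$, so that of the difference is
  $O(r^{-2\varepsilon})$. The same two estimates hold for $\varphi-\varphi_0$. Since
  $16\varepsilon<4$, the form $\varphi$ extends to $M$ as a $\G_2$-structure of
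  class $W^{1,8}$.

  By Lemma~\ref{lem:regularity}, $\varphi$ is smooth in harmonic coordinates. These
  form a smooth atlas, compatible with the given one on $M_0$, because harmonic
  functions of a smooth metric are smooth. The torus acts by isometries, hence
  smoothly. The orbit over $x_v$ has stabiliser $S_v$, and there $\nu=v/\kappa$ by
  continuity. So its weight is~$v$.
\end{proof}

\section{Examples and consequences}
\label{sec:examples}

The next result, with Proposition~\ref{prop:necessary} and
Theorem~\ref{thm:existence}, completes the proof of the Main Theorem.

\begin{proposition}\label{prop:topology}
  Let $M$ be a compact connected nearly parallel $\G_2$-manifold with effective
  $T$-action and $k$ weights. The weights determine $M$ up to equivariant
  diffeomorphism. We have $b_2(M)=k-5$ and $b_3(M)=3k-10$, and the universal cover
  of $M$ is proper.
\end{proposition}

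\begin{proof}
  The manifold $M$ is the union of tubes $T\times_{S_v}D^4$ and a principal bundle
  over the complement of $k$ open balls in $S^3$. The weights determine the tubes
  and the Chern class of the bundle. The gluing maps are unique up to isotopy,
  because the spaces of orientation-preserving diffeomorphisms of $S^2$ and of
  maps $S^2\to T$ are connected. This proves the first claim.

  We use real coefficients. The base $Q_0$ of $M_0$ is homotopy equivalent to a
  wedge of $k-1$ two-spheres. As $\cV$ spans, the Chern class gives an injection
  $\lt^*\to H^2(Q_0)$. So in the Serre spectral sequence, each differential
  $\Lambda^n\lt^*\to H^2(Q_0)\otimes\Lambda^{n-1}\lt^*$ with $n\ge1$ is injective.
  Hence $b_2(M_0)=(k-1)-4$ and $b_3(M_0)=4(k-1)-6$, and $H_3(T)\to H_3(M_0)$ is
  zero. The Thom isomorphism gives $b_2(M)=b_2(M_0)$ and an exact sequence
  \begin{equation*}
    0\to H^3(M)\to H^3(M_0)\to\bR^k\to H^4(M).
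  \end{equation*}
  The last map sends the basis vectors to the Poincar\'e duals of the singular
  orbits. Each singular orbit is homotopic to a three-torus in a free orbit, so
  this map is zero. Thus $b_3(M)=4k-10-k$.

  A finite cover of $T$ acts on the universal cover, so we may assume $M$ is simply
  connected. Since $b_3(M)\ge5$, it is not a sphere and the cone is not flat. An
  invariant parallel form of positive degree on the cone has an invariant
  primitive, given by contraction with the Euler field, so it vanishes on the
  orbits. If the holonomy is $\SU(4)$, then $T$ fixes one parallel spinor, and
  hence the whole two-dimensional space of them. So it preserves the K\"ahler form
  and the complex volume form. The free orbits are then Lagrangian, but a complex
  volume form does not vanish on a Lagrangian plane. If the holonomy is $\Sp(2)$,
  then $T$ acts on the K\"ahler forms through $\SO(3)$, so a three-torus preserves
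  all of them. The tangent space to one of its free orbits then has quaternionic
  span of dimension twelve, which is impossible. By~\cite{bar}, the holonomy is
  $\Spin(7)$.
\end{proof}

\begin{example}\label{ex:five}
  Let $w_1,\dots,w_4$ be the standard basis of $\bZ^4$, and take
  \begin{equation*}
    \cV=\{w_1,\ w_2,\ w_3,\ w_4,\ -w_1-w_2-w_3-w_4\}.
  \end{equation*}
  Then $M$ is simply connected with $b_2=0$ and $b_3=5$. To identify it, consider
  the moment-angle manifold $Z$ of a pentagon. This carries an action of $T^5$ and
  is diffeomorphic to $\#5(S^3\times S^4)$, see~\cite{mcgavran,bm}. The subtorus
  $\{t_1\cdots t_5=1\}$ has orbit space $S^3$. It acts freely except over the five
  vertices, where the stabilisers are the circles $t_lt_{l+1}=1$ in the coordinate
  two-tori, $l\in\bZ/5$. Any four of their standard generators form a basis of the
  lattice, and the only relation among the five is that they sum to zero. So for
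  one orientation of $Z$ the Chern classes agree with those of $M$. The first
  paragraph of the proof above now shows that $M$ is diffeomorphic to
  $\#5(S^3\times S^4)$.
\end{example}

\begin{corollary}
  For every $n\ge0$ there is a compact, simply connected, proper nearly parallel
  $\G_2$-manifold with $T^4$-symmetry, $b_2=n$ and $b_3=3n+5$.
\end{corollary}

\begin{proof}
  Start with the set in Example~\ref{ex:five} or with
  \begin{equation*}
    \{w_1,\ w_2,\ -w_1-w_2,\ w_3,\ w_4,\ -w_3-w_4\},
  \end{equation*}
  and add pairs $\pm(w_1+lw_2)$ for distinct $l\ge2$. This gives sets of every size
  $k\ge5$ that satisfy \eqref{eq:balanced} and generate $\bZ^4$.
\end{proof}

By~\cite{sww}, the coindex of the Einstein metric of a complete nearly parallel
$\G_2$-manifold is at least $b_3$. So these examples are linearly unstable, with
arbitrarily large coindex.

\end{document}
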